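# Resolution with Counting: Convex Clauses and Dag-Like Lower Bounds for CNF Formulas

Claude

*Autonomous unpublished manuscript*

## Abstract

Part and Tzameret proved an exponential lower bound for dag-like resolution over linear equations, Res(lin$_{\mathbb Q}$). Their hard instance is one equation with exponentially large coefficients, and their argument does not apply to CNF formulas.

We prove exponential dag-like lower bounds for explicit CNF formulas against refutations with polynomially bounded coefficients whose clauses are convex, or nearly so. Neither width nor depth is restricted. The bound covers all of R(CP\*), Krajíček's resolution over linear inequalities with small coefficients, for which, to our knowledge, no super-polynomial lower bound was known. The main new tool bounds the probability that many independent facets of a polytope are nearly tight at a random boolean point.

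For unrestricted Res(lin$_{\mathbb Q}$), where CNF lower bounds remain open, we strengthen the subset-sum bound to $2^{n/4}$ resolution steps.

## 1 Introduction

Resolution cannot count efficiently, and two natural extensions repair this. In Res(lin$_R$) [RT08, PT21], a proof-line is a disjunction of linear equations over a ring $R$. In R(CP) [Kra98], it is a disjunction of integer linear inequalities. We write R(CP\*) for R(CP) with coefficients in unary. Res(lin$_{\mathbb Q}$) polynomially simulates R(CP\*) [RT08].

Part and Tzameret [PT21] showed that dag-like Res(lin$_{\mathbb Q}$) refutations of $1+2x_1+\dots+2^nx_n=0$ have size $2^{\Omega(n)}$. Alekseev [Ale26] extended the hardness of this principle to polynomial calculus with extension variables. Both results depend on the large coefficients of the axiom.

Over prime fields, the CNF problem was recently settled by Braun [Bra26] for $\mathbb F_2$ and by Pang [Pan26] for every fixed $\mathbb F_p$; see also [Con26]. These proofs reduce size to polynomial calculus degree. That reduction is unavailable over $\mathbb Q$, where Tseitin formulas have large degree and yet short refutations [RT08].

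In characteristic zero, the CNF lower bounds we know of restrict the proof in one of three ways:

- its clauses are narrow [Kra98];
- its clauses have a special form with few distinct coefficient patterns [RT08];
- it is tree-like [PT21, BFI+18, FGI+21, GP24].

### 1.1 Our Results and Techniques

#### 1.1.1 Background

Res(lin$_{\mathbb Q}$) derives $C\vee D\vee(\alpha f+\beta g=0)$ from $C\vee(f=0)$ and $D\vee(g=0)$. It also has the boolean axioms, weakening, and deletion of false constant equations.

Scale each non-constant equation of a clause to the form $f=b$, where $f$ is homogeneous with coprime integer coefficients, the first nonzero one positive. Call $f$ a *direction* of the clause. The *weight* of a refutation is the largest absolute value of a coefficient of a direction, or, in R(CP), of a variable in an inequality.

Let $im_2(f)$ be the set of values of $f$ on boolean points. A direction $f$ is *convex* in a clause if the values $b\in im_2(f)$ for which $f=b$ is absent form an interval of $im_2(f)$. Literals give convex directions. So do the clauses $\mathsf{Im}(f)$ and $\langle f\ne A\rangle$ of [PT21], and the clauses expressing $f\ge b$. The clause expressing "$f$ is even" in general does not.

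The *defect* of a refutation is the largest number of non-convex directions in one of its clauses. The number of convex directions is not limited.

#### 1.1.2 Lower Bounds for CNF Formulas

**Theorem** (Corollary 12; Main dag-like lower bound). *For every $c\ge1$ there are $\varepsilon>0$ and explicit unsatisfiable CNF formulas, of size $L\to\infty$ and width $O(\log L)$, for which the following require size $2^{L^\varepsilon}$:*

1. *dag-like Res(lin$_{\mathbb Q}$) refutations of weight at most $L^c$ and defect at most $L^\varepsilon$;*
2. *dag-like R(CP) refutations of weight at most $L^c$.*

When coefficients are counted in unary, one family of formulas suffices and no assumption on weight is needed.

**Theorem** (Corollary 13; Lower bound for R(CP\*)). *There are explicit unsatisfiable CNF formulas of size $L\to\infty$ whose dag-like R(CP\*) refutations have size $L^{\Omega(\sqrt{\log L/\log\log L})}$.*

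The proof is in three stages. A disjunction of inequalities is falsified on a polytope. First, we show that at a random boolean point the nearly tight facets of a polytope have small rank in a robust sense, with exponentially small failure probability (Theorem 3). The bound for a single tight facet is due to Nazarov [Naz03] in Gaussian space, and to Kane [Kan14] and O'Donnell, Servedio and Tan [OST22] on the cube. A union bound over a whole refutation needs the higher-order statement. We obtain it by bounding the volume of the gradient image of a convex function, adapting Alexandrov's classical argument to the faces of the cube.

Second, we hide a small lifted Tseitin formula at a random position inside a large one. After this restriction, each proof-line is handled by a short communication protocol. Large coefficients on few variables are treated by an encoding argument in the style of the switching lemma [Hås86, Raz95]. The remaining coefficients are treated by Theorem 3, one scale at a time. Routing Tseitin variables along random paths goes back to [PRST16, Hås20], and randomly self-reducible gadgets were used in [GP18].

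Third, the protocols combine into a rectangle-dag that is too small for the lifting theorem of Garg, Göös, Kamath and Sokolov [GGKS20].

#### 1.1.3 Unrestricted Refutations

Convexity and bounded weight are both essential to this argument. We obtain no CNF lower bound for Res(lin$_{\mathbb Q}$) with arbitrary defect, or for R(CP) with exponential weight. For the unrestricted system we prove the following refinement of the main theorem of [PT21], whose proof gives size about $2^{0.069n}$.

**Theorem** (Theorem 14; Subset-sum lower bound). *For $n\ge5$, every Res(lin$_{\mathbb Q}$) refutation of $1+2x_1+\dots+2^nx_n=0$ has at least $2^{n/4}$ resolution steps.*

## 2 Preliminaries

### 2.1 Notation

Implications are over boolean assignments, $\log$ is binary, and norms are Euclidean.

Suppose the coordinates of a vector $a$ are divided into blocks $a_s$. Write $\|a\|_{-B}$ for its norm outside a set $B$ of blocks. Call $a$ **$(w,\Lambda)$-small** if $\|a\|_{-B}\le\Lambda$ for some $B$ with $|B|\le w$. Adding the $w$ largest remaining blocks gives an **exceptional set** $B$ with
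$$|B|\le2w,\qquad \|a\|_{-B}\le\Lambda,\qquad \|a_s\|\le\Lambda/\sqrt w\quad(s\notin B).$$
A sequence $a_1,\dots,a_t$ is **$(w,\Lambda)$-independent** if none of the sets $a_i+\mathrm{span}(a_1,\dots,a_{i-1})$ contains a $(w,\Lambda)$-small vector.

We use the Sauer–Shelah bound: affine halfspaces cut out at most $(M+1)^{t+1}$ subsets of $M$ points in $\mathbb R^t$.

### 2.2 Propositional Proof Systems

A *condition* is a statement $f\in Z$, where $f$ is a homogeneous integer linear form and $Z\subseteq\mathbb Z$. It is an *inequality* if it has the form $f\ge b$.

A **$k$-local refutation** of a CNF $\Phi$ is a sequence of disjunctions of conditions, ending with the empty disjunction. Each line $C$ has at most $k$ disjuncts that are not inequalities, and satisfies one of the following.

- **(L1)** $C$ has at most $k$ disjuncts and is implied by one clause of $\Phi$.
- **(L2)** There are earlier lines $C_1,C_2$, possibly equal, such that for all $A_1\in C_1$ and $A_2\in C_2$, the conjunction $A_1\wedge A_2$ implies the disjunction of at most $k$ disjuncts of $C$.

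Its size is the number of lines plus the number of occurrences of disjuncts. Its weight is the largest absolute value of a coefficient in its forms.

**Proposition 1.** *Let $\Phi$ have width at most $k/2$, where $k\ge6$. An R(CP) refutation of $\Phi$, or a Res(lin$_{\mathbb Q}$) refutation of defect at most $k$, yields a $k$-local refutation with no larger weight and at most a constant factor larger size.*

*Proof.* The axioms of R(CP) are the clauses of $\Phi$, the bounds $0\le x\le1$, and the splits $f\ge b\vee -f\ge1-b$. They satisfy (L1). Its rules are weakening, addition, multiplication, rounded division, cut, and deletion of a false constant inequality. Each acts on at most one disjunct per premise and copies the rest, so (L2) holds.

In a Res(lin$_{\mathbb Q}$) clause, group the equations by direction. A convex group is equivalent to a disjunction of at most two inequalities, and any other group to one condition. Drop false constant equations and replace $0=0$ by $0\ge0$. The axioms then satisfy (L1).

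In a resolution step, $A_i$ implies the disjunction of its group. Each equation of that group is either resolved upon or copied. So $A_1\wedge A_2$ implies the disjunction of at most three groups of the conclusion, that is, of at most six disjuncts. The unary rules are immediate. ∎

### 2.3 Rectangle-Dags

A *rectangle-dag* for a two-party search problem is a rooted dag of fan-out at most two, with a combinatorial rectangle at each node. The root holds all inputs. Each internal rectangle is covered by those of its children. Each leaf has an answer valid on its entire rectangle.

Fix an explicit family of connected cubic expanders $H=(V,E)$, with $n=|V|$ sufficiently large. Let $\tau\in\mathbb F_2^V$ be the indicator of a vertex $v_0$. Alice holds a pointer $x_e\in\{0,1\}^{\log m}$ and Bob holds a table $y_e\in\{0,1\}^m$ for every edge $e$. A vertex $v$ is **violated** if
$$\sum_{e\ni v}y_e[x_e]\ne\tau_v\quad\text{in }\mathbb F_2.$$

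**Theorem 2** ([GGKS20, Theorem 1] with [BW01]). *For a suitable power of two $m$ with $n^6\le m\le n^{O(1)}$, every rectangle-dag that finds a violated vertex has size $2^{\Omega(n)}$.*

Indeed, [GGKS20] shows that if a CNF on $n'$ variables has resolution width $w$, then its falsified-clause problem, composed with a large enough polynomial-size index gadget, needs rectangle-dags of size $(n')^{\Omega(w)}$. The Tseitin formula of $H$ has width $\Omega(n)$ [BW01]. Passing from a violated vertex to a falsified clause costs a factor $O(m^3)$. We fix this $m$ from Section 2.4 on, except in Theorem 3, where it is arbitrary.

### 2.4 Hard Instances

Let $N=2^\ell$. A **site** is a tuple $s=(v,i,e,\omega)$ with $v\in V$, $i\in\{0,1\}^\ell$, $e\ni v$, and $\omega$ a binary string of length at most $\ell$. We say that $(v,i)$ *owns* $s$. Consider the system $\mathbf Az=\mathbf b$ over $\mathbb F_2$:
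$$\begin{aligned}
z_{v,i,e,\omega}&=z_{v,i,e,\omega0}+z_{v,i,e,\omega1}&&(|\omega|<\ell),\\
z_{u,i,e,j}&=z_{v,j,e,i}&&(e=uv,\ i,j\in\{0,1\}^\ell),\\
\textstyle\sum_{e\ni v}z_{v,i,e,\emptyset}&=[(v,i)=(v_0,0^\ell)].
\end{aligned}$$
The last equation is the *root equation* of $(v,i)$, and $\mathbf e_{v,i}$ denotes its unit vector. This is the Tseitin system of a connected graph. Hence $\mathbf Az=\mathbf b'$ is solvable exactly when $\mathbf b'$ has even weight.

Each site gets at most $2m$ boolean variables: a pointer $p\in\{0,1\}^{\log m}$, a table $Y\in\{0,1\}^m$, and a bit $\sigma$. An assignment to them is a *state*, and its *value* is $Y[p]\oplus\sigma$.

The CNF $\Phi_{n,\ell}$ says that the values satisfy $\mathbf Az=\mathbf b$. For each equation, it has one clause forbidding each violating choice of pointers, pointed table bits, and bits $\sigma$. It is unsatisfiable and has width at most $3(\log m+2)$.

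Throughout, $q,k\ge1$ are integers with
$$N\ge m^{2000q},\qquad (q+4)\ell\le k\le n^{1/(800q)}.\tag{1}$$
The size of $\Phi_{n,\ell}$ and its number of variables then lie between $N^2$ and $N^3$.

## 3 Tight Facets at a Random Boolean Point

In this section we prove the geometric estimate. We assign to each bad point a region of large volume inside a fixed box, and use convexity to show that these regions are disjoint. Blocks here are single coordinates.

**Theorem 3.** *Let $m$ be sufficiently large, $1\le t\le m$, and $M,S\le e^m$. Let $w\ge1$ be an integer, $\lambda>0$, and $r\ge4m/\sqrt w$. Let $G_1,\dots,G_S$ be affine functions on $\mathbb R^M$ with $(w,1)$-small linear parts $a_j$. Let $\mathcal T$ be the set of $t$-tuples of indices whose linear parts are $(m^3w,\lambda)$-independent.*

*Call $\eta\in\{0,1\}^M$* bad *if $G_j(\eta)\le r$ for all $j$, and some $T\in\mathcal T$ has $G_j(\eta)\ge-r$ for all $j\in T$. Then the fraction of bad points is at most*
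$$2^{-m}+\left(m^{11}r/\lambda^2\right)^t.$$

*Proof.* Put $\Delta=1/\sqrt w$ and fix exceptional sets $B_j$. Write $\eta^Z$ for $\eta$ with the coordinates in $Z$ flipped.

**Step 1: few coordinates are steep.** This step is an encoding argument like that of [PPZ99]. Let $\bar G=\max(r,G_1,\dots,G_S)$. Call $s$ *steep* at $\eta$ if $\bar G(\eta^s)>\bar G(\eta)+4m\Delta$.

Suppose $\eta$ has at least $D=20m^2w$ steep coordinates, and fix $D$ of them. For each, choose $j(s)$ with $G_{j(s)}(\eta^s)=\bar G(\eta^s)$. Necessarily $s\in B_{j(s)}$. Call a set $Z$ of $2m$ of these coordinates *clean* if $Z\cap B_{j(s)}=\{s\}$ for all $s\in Z$. A random $Z$ fails to be clean with probability at most $(2m)^2\cdot2w/D<1/2$.

Let $Z$ be clean and $s\in Z'\subseteq Z$. Then $G_{j(s)}(\eta^{Z'})>\bar G(\eta)+2m\Delta$. No $G_j$ with $B_j\cap Z'=\emptyset$ is that large at $\eta^{Z'}$. So the first maximizer $j$ at $\eta^{Z'}$ has an element of $Z'$ in $B_j$.

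Undoing the flips one by one, we recover $(\eta,Z)$ from $\eta^Z$ and $2m$ numbers in $[2w]$. The fraction of such $\eta$ is therefore at most
$$2(2w)^{2m}\Big/\binom D{2m}\le2(5m)^{-2m}.$$

**Step 2: the point is balanced.** Consider all sets
$$Z=\Big\{s:\sum_{j\in T}\mu_ja_{j,s}>u\Big\}\qquad(T\in\mathcal T,\ \mu_j,u\in\mathbb R).$$
There are at most $S^t(M+1)^{t+1}\le e^{3m^2}$ of them. By Hoeffding's inequality, all but a fraction $2e^{-3m^2/2}$ of the points satisfy
$$\Big|\sum_{s\in Z}(2\eta_s-1)\Big|\le3m\sqrt{|Z|}\quad\text{for all these }Z.\tag{2}$$
Let $\mathcal A$ be the set of bad points that satisfy (2) and have fewer than $D$ steep coordinates. Steps 1 and 2 discard at most a fraction $2^{-m}$ of the cube.

**Step 3: a convex function.** Put $R=10mr$ and
$$F_T=20m^2\sum_{j\in T}e^{G_j/R},\qquad F=\max_{T\in\mathcal T}(F_T+\gamma_T).$$
Choose the offsets $\gamma_T$ independently from the exponential distribution of mean one. We have $\Pr[\gamma_T>u+1]\ge e^{-1}\Pr[\gamma_T>u]$ for every real $u$. So at any fixed point, the maximizer wins by at least 1 with probability at least $1/e$. All offsets are at most $2m^2$ except with probability $e^{-m^2}$.

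Fix offsets in $[0,2m^2]$ for which the winning margin is at least 1 on a set $\mathcal A'\subseteq\mathcal A$ with $|\mathcal A'|\ge|\mathcal A|/3$.

Let $\eta\in\mathcal A'$ have winner $T$. Comparing $T$ with a tuple witnessing badness gives
$$\sum_{j\in T}e^{G_j(\eta)/R}\ge te^{-r/R}-0.1\ge t-0.2.$$
Each term is at most $1+1/(5m)$, so each is at least $0.6$.

Call a coordinate *usable* if it is not steep at $\eta$ and lies outside $\bigcup_{j\in T}B_j$. At most $m^3w$ coordinates are unusable. For a set $I$ of $t$ usable coordinates, let $A_I$ be the matrix $(a_{j,s})_{j\in T,s\in I}$. We consider only those $I$ with $\det A_I\ne0$.

Put $\kappa=1/(100m^4)$. Let $\Omega(\eta,I)\subseteq[0,1]^M$ consist of the points $\theta$ that equal $\eta$ outside $I$ and satisfy $0<|\theta_s-\eta_s|<\kappa$ on $I$.

We claim that $T$ is still the unique winner at every such $\theta$. For $j\in T$ we have $|G_j(\theta)-G_j(\eta)|\le\kappa r$. Hence $e^{G_j(\theta)/R}\in[1/2,2]$ and $F_T(\theta)\ge F_T(\eta)-4m^2\kappa$.

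For the other tuples, note that $\theta$ is a convex combination of $\eta$ and the points $\eta^s$, $s\in I$, with total weight at most $m\kappa$ on the latter. No $s\in I$ is steep, so every $G_j(\eta^s)\le2r$. Convexity gives $F_{T'}(\theta)\le F_{T'}(\eta)+40m^4\kappa$ for every $T'$. The two changes total less than 1, which proves the claim.

Thus, with $\mu=20m^2/R$, on $\Omega(\eta,I)$ we have
$$g(\theta):=\nabla F(\theta)=\sum_{j\in T}\mu_ja_j,\qquad \mu_j=\mu e^{G_j(\theta)/R}\in[\mu/2,2\mu].$$
The Hessian in the coordinates $I$ is $A_I^{\mathsf T}\mathrm{diag}(\mu_j/R)A_I$. It is positive definite, with determinant at least $(\mu/2R)^t(\det A_I)^2$.

**Step 4: a region of large volume.** Let $\bar g$ be $g$ with every entry truncated to $[-\epsilon,\epsilon]$, where $\epsilon=3m\mu\Delta$. Entries outside $\bigcup_{j\in T}B_j$ are unchanged, including those in $I$. Therefore
$$\|\bar g\|\le\epsilon\sqrt{2mw}+2m\mu\le m^2\mu=:\nu.$$
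Write $\bar g_s=\int_0^\epsilon([g_s>u]-[-g_s>u])\,du$. Each level set here has size at most $\min(M,\nu^2/u^2)$, so (2) gives
$$\Big|\sum_s(2\eta_s-1)\bar g_s\Big|\le6m\int_0^\nu\min(\sqrt M,\nu/u)\,du\le6m^2\nu.$$

Put $L=m^3\nu$. Let $\mathcal Z(\eta,I)$ be the set of $z\in(-L,L)^M$ such that, for some $\theta\in\Omega(\eta,I)$,
$$z_s=\bar g_s(\theta)\ \ (s\in I),\qquad z_s>\bar g_s(\theta)\ \ (\theta_s=1),\qquad z_s<\bar g_s(\theta)\ \ (\theta_s=0).$$
For fixed $\theta$, the coordinates outside $I$ range over a box of volume $L^{M-t}\prod_{s\notin I}(1-u_s)$, where $u_s=(2\eta_s-1)\bar g_s/L$. We have $|\sum_{s\notin I}u_s|\le7/m$ and $\sum u_s^2\le m^{-6}$. Since $\ln(1-u)\ge-u-u^2$ for $|u|\le1/2$, the product is at least $1/2$.

The map $\theta\mapsto(g_s(\theta))_{s\in I}$ is injective on $\Omega(\eta,I)$ by strict convexity. Changing variables gives
$$\mathrm{vol}\,\mathcal Z(\eta,I)\ge\tfrac12L^{M-t}(\kappa\mu/2R)^t(\det A_I)^2.\tag{3}$$

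**Step 5: the regions are disjoint.** Suppose $z$ arises from both $\theta\in\Omega(\eta,I)$ and $\theta'\in\Omega(\eta',I')$, with gradients $g$ and $g'$.

If $\theta_s>\theta'_s$, then $\theta_s>0$ and $\theta'_s<1$, so $\bar g_s\le z_s\le\bar g'_s$. Unless $s\in I\cap I'$, one of these inequalities is strict, and then $g_s<g'_s$. If $s\in I\cap I'$, then $g_s=g'_s$. The case $\theta_s<\theta_s'$ is symmetric.

Thus every term of $\langle g-g',\theta-\theta'\rangle$ is nonpositive. Convexity of $F$ makes the sum nonnegative. So $\theta$ and $\theta'$ agree outside $I\cap I'$, and in particular $I=I'$.

If $\theta\ne\theta'$, strict convexity of $F_T$ in the coordinates $I$ gives
$$F(\theta')\ge F_T(\theta')+\gamma_T>F(\theta)+\langle g,\theta'-\theta\rangle.$$
Together with $F(\theta)\ge F(\theta')+\langle g',\theta-\theta'\rangle$, this makes the sum positive, a contradiction. Hence $\theta=\theta'$, and so $(\eta,I)=(\eta',I')$.

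Finally, by Cauchy–Binet, $\sum_I(\det A_I)^2$ is the Gram determinant of the vectors $a_j$, $j\in T$, restricted to the usable coordinates. By independence, each of these restricted vectors is at distance more than $\lambda$ from the span of its predecessors. So the sum is at least $\lambda^{2t}$.

Summing (3) inside a box of volume $(2L)^M$ yields
$$\frac{|\mathcal A|}{2^M}\le6\left(\frac{2RL}{\kappa\mu\lambda^2}\right)^t=6\left(\frac{2000\,m^{10}r}{\lambda^2}\right)^t\le\left(\frac{m^{11}r}{\lambda^2}\right)^t.\qquad∎$$

## 4 Random Restrictions

In this section we embed the problem of Theorem 2 into $\Phi_{n,\ell}$. We show that the position of the embedding is hidden, and transfer Theorem 3 to the rest of the formula. From now on, blocks are sites.

A random restriction $\rho$ consists of:

- independent uniform *locations* $\phi(v)\in\{0,1\}^\ell$, for $v\in V$;
- a uniform solution $z^*$ of $\mathbf Az^*=\mathbf b+\mathbf e_{v_0,\phi(v_0)}$;
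- an independent uniform pointer $p^*$ and table $Y^*$ for each site.

For $e=uv$, the *path* $P_e$ consists of the sites $(u,\phi(u),e,\omega)$ with $\omega$ a prefix of $\phi(v)$, and the sites $(v,\phi(v),e,\omega)$ with $\omega$ a prefix of $\phi(u)$. The paths are disjoint, and
$$\mathbf A1_{P_e}=\mathbf e_{u,\phi(u)}+\mathbf e_{v,\phi(v)}.$$
The $3n(\ell+1)$ sites on paths are *live*. The others are *dead*.

Inputs $x,y$ define an assignment $X(x)$ to $\Phi_{n,\ell}$; we suppress $y$ and $\rho$ in the notation. A dead site $s$ gets the state $(p^*,Y^*,Y^*[p^*]\oplus z^*_s)$. A site $s\in P_e$ gets
$$p=p^*\oplus x_e,\qquad Y[i]=Y^*[i]\oplus y_e[i\oplus p^*],\qquad\sigma=Y^*[p]\oplus z^*_s,\tag{4}$$
which has value $z^*_s\oplus y_e[x_e]$. The next lemma is immediate.

**Lemma 4.**

1. *Given $\rho$, each bit of $X(x)$ depends on $x$ alone or on $y$ alone.*
2. *The equations falsified by $X(x)$ are exactly the root equations of $(v,\phi(v))$ for violated $v$.*
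3. *Given $x,y,\phi,z^*$, the states are independent, and each is uniform among the states of its value.*

**Lemma 5** (Hiding). *Fix $y$, a set $R\subseteq V$, and inputs $\zeta_1,\dots,\zeta_h$ of Alice. Suppose these inputs agree on all edges incident to $R$ and violate no vertex of $R$. Then $\phi|_R$ is independent of $(\phi|_{V\setminus R},X(\zeta_1),\dots,X(\zeta_h))$.*

*Proof.* Let $E_R$ be the set of edges incident to $R$. For $e\in E_R$, let $u_e$ be the common value of $y_e[(\zeta_i)_e]$. Given $\phi$, the vector $z'=z^*+\sum_{e\in E_R}u_e1_{P_e}$ is a uniform solution of
$$\mathbf Az'=\mathbf b+\sum_v\Big(\tau_v+\sum_{e\in E_R,\,e\ni v}u_e\Big)\mathbf e_{v,\phi(v)}.$$
The coefficient of every $v\in R$ vanishes. So the distribution of $z'$ does not depend on $\phi|_R$.

Given $\phi$ and $z'$, the sites are independent. A site on a path $P_e$ with $e\notin E_R$ follows (4) with $z^*_s=z'_s$, and these paths do not depend on $\phi|_R$. Every other site has the same state in all the $X(\zeta_i)$, uniform among the states of value $z'_s$. This description does not involve $\phi|_R$. ∎

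**Lemma 6.** *Let $X$ assign independent states to at most $e^m$ sites, each uniform among the states of a prescribed value. Let $G_j$ be at most $e^m$ affine functions of $X$ with $(w,\Lambda)$-small linear parts. Let $1\le t\le m$, $2m^{17}K^2\le\sqrt w$, and $r=m^3\Lambda/\sqrt w$.*

*With probability at most $3\cdot2^{-t}$, all $G_j(X)\le r$ and some $t$ functions with $(64m^4w,\Lambda/K)$-independent linear parts all have $G_j(X)\ge-r$.*

*Proof.* Draw two independent states $X^0_s,X^1_s$ per site and a uniform boolean vector $\eta$, and set $X_s=X_s^{\eta_s}$. A linear part $a$ becomes the vector $\hat a_s=a_s\cdot(X^1_s-X^0_s)$ of coefficients of $\eta$. Always $\hat a_s^2\le2m\|a_s\|^2$.

In $\pm1$ notation, the bits of a random state of given value are unbiased. They are uncorrelated, except for a correlation $\pm1/m$ between $\sigma$ and each table bit. So their covariance matrix has least eigenvalue at least $1-1/\sqrt m\ge1/2$. It follows that $\mathbb E\hat a_s^2\ge\|a_s\|^2/4$. Hence, for $a_s\ne0$,
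$$\Pr\big[\hat a_s^2>\|a_s\|^2/8\big]\ge1/(16m).$$

We claim that, except with probability $2^{-m}$, every $a$ in the span of any $t$ of the linear parts and every $u>0$ satisfy
$$\#\{s:\hat a_s^2>u\}\ge\frac{\#\{s:\|a_s\|^2>8u\}}{32m}-m^3.\tag{5}$$
As a random variable, the left side is determined by the set of triples $(s,X_s,X'_s)$ with $a_s\cdot(X_s-X'_s)>\sqrt u$. By Sauer–Shelah there are at most $e^{m^2}(e^m4^{2m}+1)^{m+1}\le e^{6m^2}$ such sets. For each, the left side is a sum of independent indicators. By the Chernoff bound, it falls below half its mean minus $m^3$ with probability at most $e^{-m^3/4}$. This proves the claim.

For any vector $v$ and integer $D\ge0$,
$$\min_{|B|\le D}\|v\|_{-B}^2=\int_0^\infty\big(\#\{s:\|v_s\|^2>u\}-D\big)_+\,du.$$
So (5) implies
$$\min_{|B|\le m^3w}\|\hat a\|^2_{-B}\ge\frac1{256m}\min_{|B|\le64m^4w}\|a\|^2_{-B}.$$

Fix pairs of states satisfying (5), and divide all $G_j$ by $m\Lambda$. Their linear parts in $\eta$ are $(w,1)$-small. The independent tuples become $(m^3w,1/(m^2K))$-independent, and $r$ becomes $m^2/\sqrt w$. By Theorem 3, the total probability is at most $2\cdot2^{-m}+(m^{17}K^2/\sqrt w)^t\le3\cdot2^{-t}$. ∎

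## 5 Dag-Like Lower Bounds for CNF Formulas

In this section we give each proof-line a protocol, bound its cost, and assemble the protocols into a rectangle-dag. The protocol does not evaluate the line exactly. It may end by certifying only that any true disjunct would expose a violated vertex nearby.

### 5.1 A Protocol for One Line

Let $C$ be a line of a $k$-local refutation of weight at most $N^q$ and size at most $2^k$. Both players know $\rho$. By Lemma 4(1), they can compute any form of $C$ at $X(x)$ with $O(k)$ bits.

They first evaluate the disjuncts that are not inequalities, and output a true one if there is one. This costs $O(k^2)$ bits. What follows does not use these bits, and "transcript" refers only to what follows.

Write the inequalities of $C$ as $F_j>0$, where $F_j=a_j\cdot X-b_j+1$ takes integer values. For rounds $i=0,\dots,i^*$, where $i^*=32(q+2)$, put
$$K=N^{1/32},\quad\Lambda_i=N^{q+2}K^{-i},\quad w_i=m^{5i}\lceil N^{1/4}\rceil,\quad\delta_i=m\Lambda_i/\sqrt{w_i}.$$
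By (1), we have $2w_i\le\sqrt N$, $\ 2m^{17}K^2\le\sqrt{w_i}$, and $(n+1)\delta_{i^*}<1$.

The transcript explicitly records:

- a set $Q$ of *queried* vertices, together with Alice's pointers $\pi$ on all edges incident to $Q$;
- a list of *named* indices $h$, together with the values $a_h\cdot X(x)$.

Both are initially empty.

At the start of round $i$, let $J$ be the set of indices $j$ for which $a_j+\mathrm{span}\{a_h:h\text{ named}\}$ contains a $(w_i,\Lambda_i)$-small vector. Fix such a vector $\tilde a_j=a_j+\sum_h\lambda_ha_h$ and an exceptional set $B_j$ for it. Define
$$\tilde F_j=F_j+\sum_h\lambda_h\,(a_h\cdot X-\text{recorded value of }h).$$
These objects depend on the transcript only, not on $\rho$. On the actual input, $\tilde F_j=F_j$. In round 0, every index is in $J$. Let
$$D_j=\{v:\ B_j\text{ contains a site owned by }(v,\phi(v))\}.$$

If $\xi$ and $\xi'$ agree on the edges incident to $D_j$, then $X(\xi)$ and $X(\xi')$ differ only on live sites outside $B_j$. Hence
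$$|\tilde F_j(X(\xi))-\tilde F_j(X(\xi'))|\le3n(\ell+1)\sqrt{2m}\,\Lambda_i/\sqrt{w_i}\le\delta_i.\tag{6}$$

**Search phase.** A *witness* is a triple $(j,U,\xi)$, with $j\in J$ and $U\subseteq V\setminus Q$, such that

- $\xi$ is an input of Alice that extends $\pi$ and violates no vertex of $U$;
- $D_j\subseteq Q\cup U$;
- $\tilde F_j(X(\xi))>(|U|+1)\delta_i$.

Bob can find all witnesses by himself. While one exists, he takes the first with $|U|$ minimum.

If $U=\emptyset$, he outputs the disjunct $F_j>0$, which is true by (6). Otherwise he announces $U$, and the vertices of $U$ and all their neighbours are queried. If one of them is violated, Bob outputs it. If not, the search continues.

**Naming phase.** Now no witness exists. Call $j\in J$ *active* if some $\xi$ extending $\pi$ violates no vertex of $D_j$ and has $\tilde F_j(X(\xi))\ge1$. If $j\in J$ is inactive, then on the actual input
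$$F_j(X(x))>0\ \Longrightarrow\ D_j\text{ contains a violated vertex}.\tag{7}$$

In round $i^*$ no index is active, since otherwise $(j,D_j\setminus Q,\xi)$ would be a witness. The protocol then ends with the output **null**.

In earlier rounds, Bob chooses a sequence of active indices whose vectors $\tilde a_j$ are $(w_{i+1},\Lambda_{i+1})$-independent and which cannot be extended. These indices are named, and the players compute their values. By maximality, every active index belongs to $J$ in the next round.

Consequently, at a null output, every $j$ satisfies (7) for some round.

### 5.2 The Cost of the Protocol

Fix $y$. In the next two lemmas we also fix a transcript up to the start of the phase, and drop the round index. Probabilities are over $\rho$ and are *not* conditioned on this transcript occurring.

**Lemma 7.** *For $d\ge1$, the probability that some answers of Alice make the search phase announce sets $U$ of total size at least $d$ is at most $2^{-d}$.*

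*Proof.* Consider a run with witnesses $(j_i,U_i,\xi_i)$, where the $U_i$ are nonempty and have total size $u\ge d$. Let $Q_i,\pi_i$ be the values of $Q,\pi$ before step $i$, and let $R=\bigcup_iU_i$. Since neighbours are queried, distinct sets $U_i$ are disjoint and non-adjacent.

Define an input $\zeta_i$ as follows. It equals $\pi_i$ on the edges incident to $Q_i$. For each $i'\ge i$, it equals $\xi_{i'}$ on the edges incident to $U_{i'}$. It is zero elsewhere. This is consistent because $\xi_{i'}$ extends $\pi_i$.

For nonempty $R'\subseteq R$, let $i=i(R')$ be least with $U_i\cap R'\ne\emptyset$. Let $j(R')$ be the first $j\in J$ with
$$\tilde F_j(X(\zeta_i))>|U_i|\,\delta\qquad\text{and}\qquad D_j\setminus R'\subseteq Q_i\cup U_i.$$
Such an index exists, because $j_i$ qualifies by (6).

Moreover, $D_{j(R')}$ meets $R'$. Otherwise $(j(R'),U_i\setminus R',\zeta_i)$ would be a witness at step $i$ with a smaller set than $U_i$. We can therefore order $R$ as $v_1,\dots,v_u$ so that, with $R_h=\{v_h,\dots,v_u\}$,
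$$v_h\in D_{j(R_h)}\qquad(h=1,\dots,u).\tag{8}$$

Now fix the sets $U_i$, the values of each $\xi_i$ on the edges incident to $U_i$, Alice's answers, and the ordering. There are at most
$$(2n)^u\,m^{3u}\,m^{9u}\,n^u\le m^{13u}$$
choices, and they determine all the $\zeta_i$. We need only consider choices that are consistent as above and in which $\xi_i$ violates no vertex of $U_i$.

For such a choice, let $\mathcal F_h$ be the information consisting of $\phi|_{V\setminus R_h}$ and the assignments $X(\zeta_i)$ with $i\le i(R_h)$. It determines whether $j(R_h)$ exists, its value, and the first $h-1$ events in (8).

The inputs $\zeta_i$ with $i\le i(R_h)$ agree on the edges incident to $R_h$ and violate no vertex of $R_h$. By Lemma 5, $\phi(v_h)$ is uniform given $\mathcal F_h$. Since $|B_j|\le\sqrt N$, the $h$-th event has conditional probability at most $1/\sqrt N$.

The total probability is at most $\sum_{u\ge d}(m^{13}/\sqrt N)^u\le2^{-d}$. ∎

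**Lemma 8.** *For $1\le d\le m$, the probability that no witness exists and the naming phase names at least $d$ indices is at most $3\cdot2^{-d}$.*

*Proof.* Condition on $\phi$, on $z^*$, and on the randomness of the live sites. Keep those $j\in J$ for which some extension $\xi$ of $\pi$ violates no vertex of $D_j$. Let $G_j$ be the maximum of $\tilde F_j(X(\xi))$ over such $\xi$.

The dead states do not depend on $\xi$. So $G_j$ is a fixed affine function of the dead states, whose linear part is the restriction of $\tilde a_j$ to the dead sites.

If there is no witness, then every $G_j\le(n+1)\delta\le m^3\Lambda/\sqrt w$. Every active index has $G_j\ge1$. Since $m^5w\ge64m^4w+3n(\ell+1)$, the sequence Bob names remains $(64m^4w,\Lambda/K)$-independent on the dead sites. Apply Lemma 6 to its first $d$ members. ∎

**Proposition 9.** *For every $y$, with probability at least $1/2$ over $\rho$, the following holds for all lines $C$ of the refutation and all $x$. The protocol uses $O(\sqrt n)$ bits and outputs one of:*

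1. *a violated vertex;*
2. *a disjunct of $C$ that is true at $X(x)$;*
3. *null. In this case the transcript and $\rho$ determine, for each disjunct $A$, a set $D(A)$ of at most $\sqrt n$ vertices that contains a violated vertex if $A$ is true at $X(x)$.*

*Proof.* Number the phases $h=0,\dots,2i^*$, omitting the last naming phase, in which nothing is named. Put $\beta_h=k^{2h+2}$ and $d_h=2\beta_h$.

For each line, each $h$, and each transcript of fewer than $\beta_h$ bits ending at the start of phase $h$, exclude the event of Lemma 7 or Lemma 8 with $d=d_h$. In a search phase, also exclude the event that some $|D_j|\ge d_h$. The locations are independent, so the latter has probability at most $2^k(n/\sqrt N)^{d_h}\le2^{k-d_h}$.

There are at most $2^k$ lines and at most $2^k$ phases. For each line and phase, the excluded probability is at most
$$2^{\beta_h}\cdot2^{k+2-d_h}\le2^{k+2-k^2}.$$
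The total is less than $1/2$.

Outside these events, phase $h$ starts with fewer than $\beta_h$ bits, by induction. Indeed, it adds $O(kd_h)$ bits, and $\beta_h+O(kd_h)<\beta_{h+1}$. The final length is less than $k^{4i^*+4}\le k^{388q}\le\sqrt n$.

For the $j$-th inequality $A$, let $D(A)$ be the union of the sets $D_j$ over the rounds in which $j\in J$. Its size is at most $\sum_hd_h\le\sqrt n$, and (7) gives the required property. At a null output the other disjuncts are known to be false, so for them take $D(A)=\emptyset$. ∎

### 5.3 The Lower Bound

**Lemma 10.** *A $k$-local refutation of $\Phi_{n,\ell}$ of weight at most $N^q$ and size at most $2^k$ yields a rectangle-dag of size $2^{O(n^{0.6})}$ that finds a violated vertex.*

*Proof.* Bob has $2^{m|E|}$ inputs. By Proposition 9 and a union bound, there is a list of $m|E|+1$ restrictions such that, for every $y$, one of them has the property in the proposition. Bob first announces such a restriction $\rho$.

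For each $\rho$, we build a dag on the rectangle of inputs for which $\rho$ is announced. Its root is the protocol tree of the empty line, whose leaves are null or give violated vertices. We continue each null leaf of each line $C$ as follows.

*Case 1: $C$ satisfies (L1).* Query $D(A)$ for all disjuncts $A$ of $C$. If no violated vertex is found, then $C$ is false at $X(x)$. So is the clause of $\Phi_{n,\ell}$ that implies $C$. By Lemma 4(2), that clause identifies a violated vertex.

*Case 2: $C$ follows from $C_1,C_2$ by (L2).* Run the protocols of $C_1$ and $C_2$. If either finds a violated vertex, output it.

If either ends at a null leaf, add an edge to the node for that leaf. Its rectangle contains the current one, and it belongs to an earlier line.

Otherwise the protocols produce true disjuncts $A_1$ and $A_2$. By (L2), these determine at most $k$ disjuncts $A$ of $C$, one of which is true. Querying their sets $D(A)$ finds a violated vertex.

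The resulting graph is acyclic. There are at most $2^k\cdot2^{O(\sqrt n)}$ null leaves per restriction. Each is continued by a protocol of $O(k\sqrt n\log m)=O(n^{0.6})$ bits. ∎

Lemma 10 and Theorem 2 give the general bound.

**Theorem 11.** *For sufficiently large $n$ and parameters satisfying (1), $\Phi_{n,\ell}$ has no $k$-local refutation of weight at most $N^q$ and size at most $2^k$.*

In both corollaries, take $\ell=2000q\log m$ and $k=\lfloor n^{1/(800q)}\rfloor$. Let $L$ be the size of $\Phi_{n,\ell}$, so $N^2\le L\le N^3$. Proposition 1 applies, because $k\ge\ell$ exceeds twice the width.

**Corollary 12.** *For every $c\ge1$ there are $q$ and $\varepsilon=\Omega(1/c^2)$ such that, for large $n$, the following refutations of $\Phi_{n,\ell}$ have size at least $2^{L^\varepsilon}$: R(CP) refutations of weight at most $L^c$, and Res(lin$_{\mathbb Q}$) refutations of weight at most $L^c$ and defect at most $L^\varepsilon$.*

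*Proof.* Take $q=3\lceil c\rceil$. Then (1) holds for large $n$, and $L^c\le N^q$. Since $L=n^{O(q)}$, we have $k=L^{\Omega(1/q^2)}$. Apply Proposition 1 and Theorem 11. ∎

**Corollary 13.** *Let $q=\lfloor\log n/(4000\log\log n)\rfloor$. Every R(CP\*) refutation of $\Phi_{n,\ell}$ has size $L^{\Omega(\sqrt{\log L/\log\log L})}$. The same holds for Res(lin$_{\mathbb Q}$) refutations of defect at most $\log^2L$ whose coefficients are integers written in unary.*

*Proof.* We have $k\ge\lfloor\log^5n\rfloor$, $(q+4)\ell=O(\log^3n)$, and $\log^2L=O(\log^4n)$. So (1) holds and the defect is at most $k$. By Proposition 1 and Theorem 11, a refutation either has a coefficient exceeding $N^q$ or has size $\Omega(2^k)$. In both cases its unary size is $\Omega(N^q)$. Finally, $q=\Theta(\sqrt{\log L/\log\log L})$. ∎

## 6 Unrestricted Lower Bounds for the Subset Sum

In this section weight and defect are arbitrary. As in [PT21], we compare the numbers of boolean zeros of $g$ and $g+af$. We replace their proof transformation by a direct soundness argument, and their counting bound by an entropy bound.

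**Theorem 14.** *Let $n\ge5$, and let $f$ be an affine function over $\mathbb Q$ that is injective and nowhere zero on $\{0,1\}^n$. Every Res(lin$_{\mathbb Q}$) refutation of $f=0$ has at least $2^{n/4}$ resolution steps.*

*Proof.* Call an affine function *popular* if it has more than $2^{3n/4}$ boolean zeros. We first show that each coset $g+\mathbb Qf$ has at most one popular member.

Let $A$ and $B$ be the boolean zero sets of $g$ and $g+af$, where $a\ne0$. For $(x,y)\in A\times B$, the integer vector $x+y$ determines $g(x)+g(y)=-af(y)$. It therefore determines $y$, and then $x$. A sum of two independent bits has entropy at most $3/2$. Applying this to each coordinate of $x+y$, for a uniform pair in $A\times B$, gives $|A||B|\le2^{3n/2}$. So $g$ and $g+af$ are not both popular.

Write $g^*$ for the popular member of the coset of $g$, if it exists. Say that a boolean point $x$ *accepts* $g=0$ if $g^*$ exists and $g^*(x)=0$. Every point accepts $f=0$, and accepts one disjunct of each boolean axiom. No point accepts $b=0$ for a nonzero constant $b$, because $b+af$ has at most one boolean zero.

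Consider a resolution step on $g=0$ and $h=0$, and a point $x$ accepting both. The function $\alpha g^*+\beta h^*$ lies in the coset of the resolvent and vanishes at $x$. If it is popular, then $x$ accepts the resolvent. Otherwise $x$ is one of its at most $2^{3n/4}$ zeros. So each step fails to preserve acceptance for at most $2^{3n/4}$ points.

With fewer than $2^{n/4}$ steps, some point would accept a disjunct of every line, including the empty one. This is impossible. ∎
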